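\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\Eh}{\widehat E}
\DeclareMathOperator{\touch}{touch}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CT}{CT}

\begin{document}

\title{A compositional shuffle theorem for paths under any curve}
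\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the compositional shuffle theorem of Carlsson and Mellit, and the shuffle theorem under any line of Blasiak, Haiman, Morse, Pun and Seelinger, to paths under an arbitrary decreasing curve. The new feature is that a path may switch branches wherever the image of the curve in the torus crosses itself, at the cost of a factor $\pm(1-q)$. For convex curves we deduce that the Schur coefficients are nonnegative for $0\le q\le 1$. We then show that they need not have nonnegative coefficients as polynomials. This disproves the convex curve conjecture of Blasiak et al., and Negu\c{t}'s conjecture on generalized $q,t$-Catalan numbers.
\end{abstract}

\maketitle

\section{Introduction}

The shuffle theorem, conjectured in \cite{HHLRU} and proved by Carlsson and Mellit \cite{CM}, writes $\nabla e_n$ as a sum over labelled Dyck paths. Their proof gives the refinement proposed by Haglund, Morse and Zabrocki \cite{HMZ}:
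\begin{equation}\label{eq:CM}
\nabla C_\alpha(1)=\sum_{\touch(\pi)=\alpha}t^{\area(\pi)}\sum_{w\in\mathcal{WP}_\pi}q^{\dinv(\pi,w)}x_w .
\end{equation}
The composition $\alpha$ records the returns of $\pi$ to the diagonal, and $C_\alpha$ is a product of Hall--Littlewood creation operators.

Mellit \cite{Mel} replaced the diagonal in \eqref{eq:CM} by that of any rectangle. Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS} went on to an arbitrary line, without the composition. The left hand side of their theorem is a symmetric function $D_b$, obtained by applying a Negu\c{t} element of the elliptic Hall algebra to $1$. Here $b=(b_1,\dots,b_l)$ lists the vertical runs of the highest path under the line. There are now also decorated \cite{DM,BGLQZ}, nonsymmetric \cite{BHMPSns}, torus link \cite{KO} and square path \cite{QZ} versions. In all of them the paths are measured against a straight line.

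The function $D_b$ is defined for every $b$, however, and it was conjectured in \cite[Conjecture 7.1.1]{BHMPS} that its Schur coefficients lie in $\N[q,t]$ whenever $b$ comes from a convex curve. Galashin and Lam \cite{GL} extended this conjecture to links. For weakly decreasing $b$ and the coefficient of $s_{1^n}$ it is an earlier conjecture of Negu\c{t}, stated in \cite[Conjecture 1.3]{GHSR} and proved there for $l\le4$. To our knowledge, no shuffle theorem for curves has been proposed.

In this paper we prove one for every decreasing curve $f$, together with a compositional refinement (Theorem \ref{thm:main}):
\begin{equation}\label{eq:intro}
D_{f,\alpha}=\sum_{\touch(\pi)=\alpha}t^{\area(\pi)}\wt(\pi)\sum_{w\in\mathcal{WP}_\pi}q^{\dinv(\pi,w)}x_w,
\qquad D_b=\sum_\alpha D_{f,\alpha}.
\end{equation}
On the left, $D_{f,\alpha}$ is given by an explicit word in the Carlsson--Mellit operators. On the right, $\pi$ is a path under $f$ which may switch branches at the double points of the image of $f$ in $\R^2/\Z^2$, and $\wt(\pi)$ has a factor $\pm(1-q)q^c$ for each switch. A generic line has no double points, so we recover the theorem of \cite{BHMPS}, now refined by recording every east step that $\pi$ shares with the highest path. For the diagonal we recover \eqref{eq:CM} term by term (Proposition \ref{prop:diag}).

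For a convex curve all the signs are $+$, and it follows that the Schur coefficients of $D_b$ are nonnegative for $0\le q\le1$ (Corollary \ref{cor:pos}). One might hope to remove the factors $1-q$ and so prove the conjectures above. We show that this is impossible: they are false for $l=10$ (Theorem \ref{thm:false}).

The proof of \eqref{eq:intro} uses nonsymmetric Hall--Littlewood polynomials $E_u$, which we index by real vectors $u$. It rests on three facts:
\begin{enumerate}
\item $D_b$ and $D_{f,\alpha}$ are sums of pairings between the $E_u$, in which $u$ is the vector of distances from a path to the curve.
\item As $u$ slides along the curve, $E_u$ changes by a two-term rule at each double point, and otherwise only by monomials.
\item After sliding one unit, each pairing is a sum over labellings.
\end{enumerate}
The third fact, the first one for $D_b$, and the second one for lines are the method of \cite{BHMPS}; we include proofs in our notation. The two-term rule is a form of the folding rule for alcove walks \cite{Sch,Ram}. Our operator words are modelled on Mellit's toric braids \cite{Mel}, and a word for $D_b$ itself was found in \cite{DIIP}. The relation between $D_b$ and curves on the torus is studied in \cite{GL}.

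\section{Paths under a curve}

\subsection{Plethystic operators}
We use plethystic notation, with $X=x_1+x_2+\cdots$ and $\Exp[X]=\sum_n h_n[X]$. Let $\Sym[X]$ be the ring of symmetric functions over $\Q(q,t)$, and let $V_k=\Sym[X][y_1,\dots,y_k]$. We write $\N=\Z_{\ge0}$, and $\one(\cdot)$ for the indicator of a statement. With $s_i$ exchanging $y_i$ and $y_{i+1}$, the operators $T_i$ of \cite{CM} are
\begin{equation}\label{eq:T}
T_iG=G+\frac{1-qy_i/y_{i+1}}{1-y_i/y_{i+1}}\,(s_iG-G).
\end{equation}
They satisfy the braid relations and
\begin{equation}\label{eq:hecke}
qT_i^{-1}=T_i+q-1,\qquad qT_i^{-1}y_i=y_{i+1}T_i .
\end{equation}
Each $T_i$ fixes $1$ and commutes with multiplication by $s_i$-invariant functions. It preserves degrees, polynomials in the $y_j$, and polynomials in the $y_j^{-1}$.

For $G\in V_k$ define $\partial G\in V_{k-1}$ and $d_+^*G\in V_{k+1}$ by
\begin{align*}
\partial G&=G[X-(q-1)y_k]\Exp[-X/y_k]\big|_{y_k^0},\\
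d_+^*G&=G[X+(q-1)ty_1](y_2,\dots,y_{k+1}),
\end{align*}
and let
\[
\psi=\frac{d_+^*\partial-\partial d_+^*}{1-q}:V_k\to V_k .
\]
Here $\partial$ is the lowering operator as normalized in \cite{Mel}. The one in \cite{CM} is $d_-=-\partial y_k$.

For Laurent polynomials in $y_1,\dots,y_l$ put
\[
\langle G,H\rangle=\CT\,(GH\Delta),\qquad
\Delta=\prod_{i<j}\frac{1-y_i/y_j}{1-qy_i/y_j},\qquad
\Omega=\Exp\Bigl[-X\sum_iy_i^{-1}\Bigr].
\]
All fractions are expanded in the ratios $y_i/y_j$ with $i<j$, and $\CT$ is the constant term in $y$. If $G$ does not involve $X$, then iterating the definition of $\partial$ gives
\begin{equation}\label{eq:iterate}
\partial^lG=\langle\Omega G,1\rangle .
\end{equation}
In the same way, $\partial^m$ is given by this formula in the last $m$ variables.

For $b\in\N^l$ with sum $n$, let
\begin{equation}\label{eq:Db}
D_b=(-1)^n\Bigl\langle\Omega\,y^b\,\frac{\prod_{i+1<j}(1-qty_i/y_j)}{\prod_{i<j}(1-ty_i/y_j)},\,1\Bigr\rangle .
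\end{equation}
This is the raising operator formula for the function called $D_{\mathbf b}\cdot1$ in \cite[Section 3]{BHMPS}.

\subsection{Curves and paths}
A \emph{curve} is a weakly decreasing function $f:[0,l]\to\R$ which is linear on each interval $[i-1,i]$, $i=1,\dots,l$. Any weakly decreasing function may be replaced by such a polygon without changing the lattice points under it. Put
\[
b_i=\fl{f(i-1)}-\fl{f(i)},\qquad n=\sum_i b_i,\qquad \theta_i=f(i)-\fl{f(i)}.
\]
A \emph{crossing} is a pair $\xi<\xi'$ in $[0,l]$ such that $\xi'-\xi$ and $f(\xi')-f(\xi)$ are integers. We always take $f$ to be generic: no $\theta_i$ is zero, no crossing has $\xi\in\Z$, and different crossings have different values of $\xi$ modulo $1$. This can be arranged by a small perturbation which preserves $b$, and which keeps $f$ convex, concave or linear if it was so. Every $b\in\N^l$ comes from some curve.

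The \emph{sign} of a crossing is that of $f'(\xi')-f'(\xi)$, which is nonzero by genericity. All crossings of a convex curve are positive, all those of a concave curve are negative, and a line has none.

\begin{defn}\label{def:path}
A \emph{path under $f$} is a left continuous step function $\pi:[0,l]\to\Z$, whose \emph{depth} $g=f-\pi$ is positive, such that
\begin{enumerate}
\item $g(0)=\theta_0$ and $g(l)=\theta_l$;
\item $\pi(i^+)\le\pi(i)$ for $i=0,\dots,l-1$, where $^+$ denotes the right limit;
\item the jumps at non-integers come in pairs $(\xi,\xi')$, called \emph{switches}, each of which is a crossing with
$g(\xi^+)=g(\xi')<g(\xi)=g(\xi'^+)$.
\end{enumerate}
The weight $\wt(\pi)$ is the product over all switches of $\pm(1-q)q^c$, where $\pm$ is the sign of the crossing and
\[
c=\#\{\eta\in\xi+\Z:\ \xi<\eta<\xi',\ g(\xi')<g(\eta)<g(\xi)\}.
\]
\end{defn}

At a switch the path jumps up at $\xi$ and down by the same amount at $\xi'$, so that the two branches exchange depths. A path without switches is an ordinary south-east lattice path, and has weight $1$. Going from right to left, a switch moves the larger of two depths to the left. Hence $g(i-1)\le\max_{j\ge i}g(j)+\max|f'|$, with $j$ running over integers, and there are finitely many paths.

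Let $\area(\pi)=\sum_{i=0}^l\fl{g(i)}$. Let $\touch(\pi)$ be the composition of $l$ whose partial sums are the integers $i\ge1$ with $g(i)<1$.

\subsection{Parking functions}
The $i$-th \emph{column} of $\pi$ is the vertical segment over $i-1$ from height $\pi(i-1)$ down to height $\pi((i-1)^+)$. It may be a single point. Its lattice points are its \emph{vertices} and its unit segments are its \emph{steps}. The depth of a vertex is its vertical distance to the curve, so every step covers a unit interval of depths.

Let $\mathcal{WP}_\pi$ be the set of labellings $w$ of the steps by positive integers which strictly increase up each column, and let $x_w=\prod_sx_{w(s)}$. For a vertex $P$, let $w^-(P)$ and $w^+(P)$ be the labels just below and just above $P$ in its column, taken to be $0$ and $\infty$ respectively when absent. Say that $P$ \emph{sees} a step $s$ if $s$ is in a column strictly to the right of $P$ and covers the depth of $P$. Define
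\begin{gather*}
\dinv(\pi,w)=\#\{(P,s):\ P\text{ sees }s,\ w^-(P)<w(s)<w^+(P)\},\\
\chi(\pi)=\sum_{w\in\mathcal{WP}_\pi}q^{\dinv(\pi,w)}x_w .
\end{gather*}
These pairs are the increasing triples of \cite{BHMPS}. The indicator of $w^-<w<w^+$ equals $\one(w^-<w)+\one(w<w^+)-1$, so
\begin{equation}\label{eq:inv}
\dinv(\pi,w)=\inv(\pi,w)+\sum_{P\text{ sees }s}\bigl(\one(P\text{ lowest})-\one(P\text{ not highest})\bigr).
\end{equation}
Here lowest and highest refer to the column of $P$, and $\inv$ counts the pairs of steps whose depth intervals have overlapping interiors and in which the deeper step has the smaller label. Thus $\chi(\pi)$ is a power of $q$ times an LLT polynomial of vertical strips.

\begin{example}
Let $(f(0),f(1),f(2))=(2.7,\,2.3,\,0.1)$, so that $b=(0,2)$. There are three ordinary paths, with $\pi(1)=2,1,0$. They contribute $qs_{11}$, $t(s_2+qs_{11})$ and $t^2s_{11}$ to $\sum_\pi t^{\area(\pi)}\wt(\pi)\chi(\pi)$. One more path switches at the negative crossing $(\frac13,\frac43)$. It takes the values $1,2,1,0$ on $(0,\frac13]$, $(\frac13,1]$, $(1,\frac43]$, $(\frac43,2]$, and contributes $(q-1)(s_2+qs_{11})$. The total is
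\[
(q+t-1)s_2+(q^2+qt+t^2)s_{11}=D_{(0,2)} .
\]
\end{example}

\subsection{The operator side}\label{sec:word}
Let $\alpha$ be a composition of $l$ with partial sums $0=p_0<p_1<\dots<p_k=l$. For $1\le j\le l$ define $r=r(j)$ by $p_{r-1}<j\le p_r$. If $j=p_r$, put $Z_j=1$. Otherwise put
\[
Z_j=T_{r-1,j}\cdots T_{1,j}\;\psi\;T_{k-1,j}\cdots T_{r,j},\qquad
T_{i,j}=\begin{cases}T_i&\theta_j>\theta_{p_i},\\ qT_i^{-1}&\theta_j<\theta_{p_i}.\end{cases}
\]
These are operators on $V_k$. We define
\[
W_{f,\alpha}=y_{r(1)}^{b_1}Z_1\,y_{r(2)}^{b_2}Z_2\cdots y_{r(l)}^{b_l}Z_l,\qquad
D_{f,\alpha}=(-1)^n\,\partial^k\,W_{f,\alpha}(1).
\]

\section{Nonsymmetric Hall--Littlewood polynomials}

\subsection{Real indices}
Call $u\in\R^l$ \emph{regular} if no $u_i$, and no difference $u_i-u_j$ with $i\ne j$, is an integer. Write $\{u_i\}$ for the fractional part, $u\equiv v$ if $u-v\in\Z^l$, and $u^*=(1-u_1,\dots,1-u_l)$. Let $T_i^u$ be $T_i$ if $\{u_i\}>\{u_{i+1}\}$, and $qT_i^{-1}$ otherwise.

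\begin{lem}
There is a unique family of Laurent polynomials $E_u$, indexed by regular $u$, such that $E_u=y^{\fl u}$ when $\fl u$ is weakly decreasing, and
\begin{equation}\label{eq:rec}
T_i^uE_u=q^{\one(u_i<u_{i+1})}E_{s_iu}.
\end{equation}
\end{lem}

\begin{proof}
Start from decreasing $u$ and use \eqref{eq:rec} as a definition. We must check that it respects the Coxeter relations of $S_l$. Applying $s_i$ twice gives $q^{-1}\cdot T_i\cdot qT_i^{-1}=1$, and distant transpositions commute. On the two sides of a braid relation the same three pairs of entries are exchanged, so the scalars agree. The operators agree because $T_i^aT_{i+1}^{a'}T_i^{a''}=T_{i+1}^{a''}T_i^{a'}T_{i+1}^a$ for all signs except $a=a''=-a'$, and that case would order three fractional parts cyclically. Finally, if $\fl u$ is weakly decreasing, then $u$ is obtained from its decreasing rearrangement by exchanging entries $u_i>u_{i+1}$ with equal integer parts. Each exchange applies $T_i$ to an $s_i$-invariant monomial.
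\end{proof}

Up to conventions these are the twisted polynomials $E^\sigma_\lambda$ of \cite{BHMPS}, where $\lambda=\fl u$ and $\sigma$ orders the fractional parts. The following properties are seen by sorting $u$. The function $E_u$ is homogeneous of degree $\sum\fl{u_i}$ and locally constant in $u$. It is a polynomial in the $y_i$ if all $u_i>0$, and in the $y_i^{-1}$ if all $u_i<1$. Adding $(1,\dots,1)$ to $u$ multiplies it by $y_1\cdots y_l$. If $u=(u',u'')$ with $u'\in\R^m$ and $\min\fl{u'}\ge\max\fl{u''}$, then
\begin{equation}\label{eq:factor}
E_u=E_{u'}(y_1,\dots,y_m)\,E_{u''}(y_{m+1},\dots,y_l).
\end{equation}

\subsection{Wall crossing}
A \emph{wall} is a hyperplane $u_j-u_i=d$ with $i<j$ and $d\in\Z$. An \emph{alcove} is a component of the complement of the walls. Let $\Eh_u=y^{-\fl u}E_u$.

\begin{lem}
The function $\Eh_u$ depends only on the alcove of $u$.
\end{lem}

\begin{proof}
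Let $u$ and $u'$ be close points of an alcove, with $u_i$ just below an integer and $u'_i$ just above it. We claim that $E_{u'}=y_iE_u$. This is clear for decreasing vectors, so it suffices to see that the claim is equivalent to the one for $s_ru,s_ru'$. The scalars in \eqref{eq:rec} are the same for $u$ and $u'$. If $r\ne i-1,i$, then $T_r^u=T_r^{u'}$ commutes with $y_i$. If $r=i$, then $T_i^u=T_i$ and $T_i^{u'}=qT_i^{-1}$, and we use the second relation in \eqref{eq:hecke}. The case $r=i-1$ is the same step reversed.
\end{proof}

\begin{prop}\label{prop:wall}
Suppose that $u$ lies on the wall $u_j-u_i=d$ and on no other. Let $u^>$ and $u^<$ be nearby points at which $u_j-u_i$ is greater and less than $d$. Then
\[
\Eh_{u^>}-\Eh_{u^<}=\begin{cases}0&d\le0,\\ (1-q)\,q^c\,(y_i/y_j)^d\,\Eh_{s_{ij}u}&d>0,\end{cases}
\]
where $s_{ij}$ exchanges $u_i$ and $u_j$, and $c=\#\{r: i<r<j,\ u_i<u_r<u_j\}$. In the second line, $\Eh_{s_{ij}u}$ is well defined by the first.
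\end{prop}

\begin{proof}
After moving $u$ slightly along the wall, no coordinate is an integer. We must then show that $E_{u^>}-E_{u^<}$ is $0$ or $(1-q)q^cE_{s_{ij}u}$ respectively.

If $d\le0$, we can sort $u$ into weakly decreasing order without exchanging $u_i$ and $u_j$. So $E_{u^>}$ and $E_{u^<}$ come from the same monomial by the same operators.

For $d>0$ we use induction on $j-i$. If $j=i+1$, then \eqref{eq:rec} gives $E_{u^>}=T_iE_{s_iu}$ and $E_{u^<}=qT_i^{-1}E_{s_iu}$, and the claim is the first relation in \eqref{eq:hecke}. To move the entry $u_j$ one place to the right, apply $T_j^u$ to the identity. This is the correct operator for all three terms, because $\{u_i\}=\{u_j\}$. It produces the scalar $q^{\one(u_j<u_{j+1})}$ on the left and $q^{\one(u_i<u_{j+1})}$ on the right. Hence the exponent grows by $\one(u_i<u_{j+1}<u_j)$, as does $c$.
\end{proof}

\begin{cor}\label{cor:tri}
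If $u_j-u_i<1$ for all $i<j$, then $\Eh_u=1$. In general, $\Eh_u$ is a polynomial in the ratios $y_i/y_j$, $i<j$, with constant term $1$.
\end{cor}

\begin{proof}
The region in the first statement is convex, contains the decreasing vectors, and meets only walls with $d\le0$. For the second statement we use induction on $\ell(u)=\sum_{i<j}\fl{|u_i-u_j|}$, which is invariant under permutations. The case $\ell(u)=0$ has just been done. Otherwise, move $u$ along a generic segment towards a point near the origin. The first wall with $d\neq0$ lowers $\ell$ by one, and the induction hypothesis applies to the other terms in Proposition \ref{prop:wall}.
\end{proof}

\subsection{Duality}
The next two propositions are due to \cite{BHMPS}. Multiplying $\Delta$ by the fraction in \eqref{eq:T} gives an $s_i$-invariant series, so $T_i$ is self-adjoint for $\langle\, ,\rangle$. If $u\equiv v$, then $T_i^u=T_i^{s_iv^*}$. For $S$ symmetric in the $y_j$, equation \eqref{eq:rec} therefore gives
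\begin{equation}\label{eq:perm}
\langle SE_{s_iu},E_{s_iv^*}\rangle\in q^{\Z}\,\langle SE_u,E_{v^*}\rangle .
\end{equation}

\begin{prop}\label{prop:orth}
If $u\equiv v$ are regular, then $\langle E_u,E_{v^*}\rangle=\one(u=v)$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:tri}, $E_uE_{v^*}\Delta$ is $y^{u-v}$ times a series in the $y_i/y_j$, $i<j$, with constant term $1$. So the pairing is $1$ if $u=v$, and it vanishes unless $\sum u_i=\sum v_i$ and $u_1\le v_1$. By \eqref{eq:perm}, it vanishes unless $u_i\le v_i$ for every $i$.
\end{proof}

\begin{prop}\label{prop:cauchy}
For regular $\theta\in(0,1)^l$ we have
\[
K(y',y):=\frac{\prod_{i<j}(1-qy'_i/y_j)}{\prod_{i\le j}(1-y'_i/y_j)}=\sum_{u\in\theta+\N^l}E_u(y')E_{u^*}(y).
\]
\end{prop}

\begin{proof}
The $E_{u^*}$ in the sum are independent by Proposition \ref{prop:orth}. Counting them in each degree shows that they form a basis of the polynomials in the $y_i^{-1}$. It therefore suffices to prove that $\langle G,K\rangle=G(y')$ for every polynomial $G(y)$. The product $GK\Delta$ is $(1-y'_1/y_1)^{-1}$ times a power series in $y_1$, so its constant term in $y_1$ is the value of that series at $y_1=y_1'$. After this substitution, the factors of $K$ and $\Delta$ with $i=1$ cancel. Now repeat with $y_2,\dots,y_l$.
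\end{proof}

\section{Characteristic functions of paths}

\subsection{Labellings}
The function $\chi(\pi)$ depends only on the depths $v_i$ of the tops and $u_i$ of the bottoms of the columns. We denote it by $\chi(u/v)$. This makes sense for any regular $u\equiv v$, if we set it to zero unless $u_i\ge v_i$ for all $i$. The following is also taken from \cite{BHMPS}.

\begin{prop}\label{prop:pieri}
We have $\langle\Omega E_u,E_{v^*}\rangle=(-1)^{\sum(u_i-v_i)}\chi(u/v)$.
\end{prop}

\begin{proof}
We claim that
\begin{equation}\label{eq:pieri}
e_a(y_1^{-1},\dots,y_l^{-1})\,E_u=\sum_{u'}q^{c(u,u')}E_{u'},
\end{equation}
where $u'$ is obtained by subtracting $1$ from $a$ different entries of $u$, and $c(u,u')=\#\{i<j:u_i<u_j,\ u'_i>u'_j\}$. For decreasing $u$, all the exponents vanish and $E_{u'}=y^{\fl{u'}}$ by Corollary \ref{cor:tri}, so the claim holds. Applying $T_i^u$ gives the claim for $s_iu$ from the one for $u$, because
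\[
c(s_iu,s_iu')+\one(u_i<u_{i+1})=c(u,u')+\one(u'_i<u'_{i+1}).
\]

Now apply the factors of $\Omega=\prod_{r\ge1}\sum_a(-x_r)^ae_a(y_1^{-1},\dots,y_l^{-1})$ to $E_u$ in the order $r=1,2,\dots$, and extract the coefficient of $E_v$ by Proposition \ref{prop:orth}. When the $r$-th factor lowers the $j$-th entry, give the label $r$ to the lowest unlabelled step $s$ of column $j$. Every labelling arises once. At that moment, the $i$-th entry is the depth of the vertex $P$ of column $i$ with $w^-(P)<r\le w^+(P)$. The pair $i<j$ is counted in \eqref{eq:pieri} exactly when $P$ sees $s$ and $w^+(P)\ne r$. So the exponents add up to $\dinv$.
\end{proof}

\subsection{Sliding along the curve}
Let $u$ and $u+\beta$ be regular, and suppose that the segment between them meets one wall at a time. A \emph{trajectory} starts at $u$ and moves with velocity $\beta$ for one unit of time. Whenever it meets a wall $u_j-u_i=d$ with $d>0$, it may jump by exchanging its $i$-th and $j$-th coordinates. Such a jump has weight $\pm(1-q)q^c$, with the sign of $\beta_i-\beta_j$, and with $c$ as in Proposition \ref{prop:wall}. The weight $\wt(\gamma)$ of a trajectory $\gamma$ is the product of the weights of its jumps.

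\begin{prop}\label{prop:slide}
We have $y^{\fl{u+\beta}-\fl u}E_u=\sum_\gamma\wt(\gamma)E_{\gamma(1)}$.
\end{prop}

\begin{proof}
A jump is a translation by the integer vector with entries $d$ and $-d$ in places $i$ and $j$. Hence all trajectories meet walls at the same finitely many times. Applying Proposition \ref{prop:wall} at each of these times gives
\[
\Eh_u=\sum_\gamma\wt(\gamma)\,y^{\gamma(1)-u-\beta}\,\Eh_{\gamma(1)}.
\]
Multiply both sides by $y^{\fl{u+\beta}}$.
\end{proof}

Return to the curve $f$. Let $\mathcal G$ be the set of sequences $g=(g_0,\dots,g_l)$ with $g_i\in\theta_i+\N$, $g_0=\theta_0$ and $g_l=\theta_l$. For $g\in\mathcal G$ put $|g|=\sum\fl{g_i}$ and
\begin{equation}\label{eq:M}
M(g)=(-1)^n\langle\Omega\,y^bE_u,E_{v^*}\rangle,\quad u=(g_1,\dots,g_l),\quad v=(g_0,\dots,g_{l-1}).
\end{equation}

\begin{cor}\label{cor:M}
We have $M(g)=\sum_\pi\wt(\pi)\chi(\pi)$, where $\pi$ runs over the paths under $f$ with depth $g_i$ at $i$ for $i=0,\dots,l$.
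\end{cor}

\begin{proof}
Take $\beta_i=f(i-1)-f(i)$. Then $u+\beta\equiv v$ and $\fl{u+\beta}-\fl u=b$. The point $u+\tau\beta$ is on a wall for the pair $i<j$ exactly when $(i-\tau,j-\tau)$ is a crossing, and the sign of that crossing is the sign of $\beta_i-\beta_j$. So Proposition \ref{prop:slide} applies. Every trajectory has $\sum(\gamma_i(1)-v_i)=n$, and Proposition \ref{prop:pieri} gives
\[
M(g)=\sum_\gamma\wt(\gamma)\,\chi(\gamma(1)/v).
\]
Define $\pi(0)=\fl{f(0)}$ and $\pi(i-\tau)=f(i-\tau)-\gamma_i(\tau)$ for $0\le\tau<1$, taking $\gamma$ right continuous. This is a weight preserving bijection from trajectories to the functions with the given depths which satisfy all of Definition \ref{def:path} except possibly (2). Condition (2) says that $\gamma_i(1)\ge v_i$ for all $i$. If it holds, then $\chi(\gamma(1)/v)=\chi(\pi)$, and if not, the term is zero.
\end{proof}

\section{Expansion of the operators}

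Let $\mathcal G_\alpha\subset\mathcal G$ consist of the sequences for which $g_i<1$ exactly when $i\in\{p_0,\dots,p_k\}$.

\begin{thm}\label{thm:expand}
We have
\[
D_b=\sum_{g\in\mathcal G}t^{|g|}M(g),\qquad D_{f,\alpha}=\sum_{g\in\mathcal G_\alpha}t^{|g|}M(g).
\]
\end{thm}

\begin{proof}
The fraction in \eqref{eq:Db} is $K((ty_1,\dots,ty_{l-1}),(y_2,\dots,y_l))$. Expand it by Proposition \ref{prop:cauchy}, using the fractional parts $\theta_1,\dots,\theta_{l-1}$. By \eqref{eq:factor}, the result is $\sum_gt^{|g|}E_uE_{v^*}$ in the notation of \eqref{eq:M}. This proves the first identity.

For the second, we begin by writing $W=W_{f,\alpha}$ in $l$ variables. Let $G$ be a function of $y_1,\dots,y_{k+e}$ not involving $X$, and let $G^+=G(y_2,\dots,y_{k+e+1})$. Substituting $X+(q-1)ty_1$ for $X$ in \eqref{eq:iterate} gives
\[
d_+^*\partial^eG=\partial^e\Bigl(G^+\prod_{i=k+2}^{k+e+1}\frac{1-qty_1/y_i}{1-ty_1/y_i}\Bigr).
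\]
Using this for both terms of $\psi$, we find
\begin{equation}\label{eq:psi}
\psi\,\partial^eG=\partial^{e+1}\Bigl(G^+\,\frac{ty_1/y_{k+1}}{1-ty_1/y_{k+1}}\prod_{i=k+2}^{k+e+1}\frac{1-qty_1/y_i}{1-ty_1/y_i}\Bigr).
\end{equation}
These identities are read coefficientwise in $t$.

Let $j_1<\dots<j_m$, with $m=l-k$, be the indices in $\{1,\dots,l\}$ which are not partial sums of $\alpha$. Then $j_\nu=\nu+r(j_\nu)-1$. The letters $y_i$ and $T_i$ in $W$ commute with $\partial^e$, so repeated use of \eqref{eq:psi} gives $W(1)=\partial^m\widehat W(1)$. Here $\widehat W$ is obtained from $W$ by raising the index of each $y_i$ and $T_i$ by the number of letters $\psi$ on its left, and replacing the $\nu$-th $\psi$ by
\[
\kappa_\nu=\frac{ty_\nu/y_{k+\nu}}{1-ty_\nu/y_{k+\nu}}\prod_{i=k+\nu+1}^{l}\frac{1-qty_\nu/y_i}{1-ty_\nu/y_i}.
\]
Thus $y_{r(j)}^{b_j}$ becomes $y_j^{b_j}$, and $Z_{j_\nu}$ becomes $L_\nu\kappa_\nu R_\nu$, where
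\[
L_\nu=\tilde T_{j_\nu-1}\cdots\tilde T_\nu,\qquad R_\nu=\tilde T_{k+\nu-1}\cdots\tilde T_{j_\nu+1},
\]
and each $\tilde T$ is $T$ or $qT^{-1}$ as prescribed in Section \ref{sec:word}.

The operators $\tilde T$ to the right of $\kappa_\nu$ do not involve $y_\nu$, and those to its left do not involve $y_{k+\nu},\dots,y_l$. In each term of $\kappa_\nu$ we may therefore move the power of $y_\nu$ to the far right of $\widehat W$, and the other variables to the far left. What remains in the middle is $Ry^bL$, with $R=R_1\cdots R_m$ and $L=L_1\cdots L_m$. Indeed, $L_\nu$ involves only the $y_i$ with $i\le j_\nu$, and $R_\nu$ only those with $i>j_\nu$.

Regard $y'=(y_1,\dots,y_m)$ and $y''=(y_{k+1},\dots,y_l)$ as separate sets of variables. By Proposition \ref{prop:cauchy},
\[
\prod_\nu\kappa_\nu=K(ty',y'')\prod_\nu\frac{ty'_\nu}{y''_\nu}=\sum_{g\in\mathcal G_\alpha}t^{|g|}E_{h}(y')E_{h^*}(y''),
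\]
where $h=(g_{j_1},\dots,g_{j_m})$. Together with \eqref{eq:iterate} and \eqref{eq:factor}, this gives
\begin{gather*}
\partial^kW(1)=\sum_{g\in\mathcal G_\alpha}t^{|g|}\,\langle\Omega\,Ry^bL\,E_{\tilde u},E_{\tilde v^*}\rangle,\\
\tilde u=(h,\theta_{p_1},\dots,\theta_{p_k}),\qquad \tilde v=(\theta_{p_0},\dots,\theta_{p_{k-1}},h).
\end{gather*}

It remains to put the entries in order. Apply $L_m,\dots,L_1$ to $E_{\tilde u}$ in turn. With $j=j_\nu$ and $r=r(j)$, the operator $L_\nu$ moves $g_j$ from place $\nu$ to place $j$, past $\theta_{p_1},\dots,\theta_{p_{r-1}}$. The factor that moves it past $\theta_{p_i}$ comes from $T_{i,j}$, so it is the operator required in \eqref{eq:rec}. The scalar is $1$ because $g_j>1>\theta_{p_i}$. Hence $LE_{\tilde u}=E_u$.

In the same way, apply the adjoints of $R_1,\dots,R_m$ to $E_{\tilde v^*}$ in turn. The adjoint of $R_\nu$ moves $1-g_j$ from place $k+\nu$ to place $j+1$, past the larger entries $1-\theta_{p_{k-1}},\dots,1-\theta_{p_r}$. Equation \eqref{eq:rec} calls for $T$ exactly when $1-\theta_{p_i}>1-\theta_j$, which is again the rule defining $T_{i,j}$. The result is $E_{v^*}$. Since $\Omega$ commutes with $R$, each pairing above equals $(-1)^nM(g)$.
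\end{proof}

\section{The shuffle theorem}

The main result now follows.

\begin{thm}\label{thm:main}
For every curve $f:[0,l]\to\R$ and every composition $\alpha$ of $l$,
\[
D_{f,\alpha}=\sum_{\touch(\pi)=\alpha}t^{\area(\pi)}\wt(\pi)\sum_{w\in\mathcal{WP}_\pi}q^{\dinv(\pi,w)}x_w,
\]
where $\pi$ runs over paths under $f$. The same sum over all paths under $f$ equals $D_b$.
\end{thm}

\begin{proof}
Insert Corollary \ref{cor:M} into Theorem \ref{thm:expand}. A path with depths $g$ has area $|g|$, and it has touch composition $\alpha$ exactly when $g\in\mathcal G_\alpha$.
\end{proof}

\subsection{The diagonal}
We use the sign conventions of \cite{CM} for $\nabla$ and $C_\alpha$. Let $\bar\omega$ send $q,t,X$ to $q^{-1},t^{-1},-X$. For $G\in V_0$ put $B_aG=\partial(y_1^aG)$, so that $C_a=-q^{1-a}\bar\omega B_a\bar\omega$. By \cite[Theorem 7.4]{CM}, there is an antilinear involution $\mathcal N$ of $\bigoplus_kV_k$ which fixes each $1\in V_k$, commutes with $d_-$, equals $\nabla\bar\omega$ on $V_0$, and satisfies $\mathcal Ny_r=z_r\mathcal N$, where
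\[
z_1=\frac{q^k}{1-q}(d_+^*d_--d_-d_+^*)T_{k-1}^{-1}\cdots T_1^{-1},\qquad z_{r+1}=q^{-1}T_rz_rT_r .
\]
For a composition $\alpha$ of $n$ with $k$ parts, applying $\mathcal N$ to $d_-^k(y_1^{\alpha_1-1}\cdots y_k^{\alpha_k-1})=(-1)^kB_\alpha(1)$ gives
\begin{equation}\label{eq:nabla}
d_-^kz_1^{\alpha_1-1}\cdots z_k^{\alpha_k-1}(1)=q^{n-k}\,\nabla C_\alpha(1).
\end{equation}

\begin{prop}\label{prop:diag}
Let $f(\xi)=n-\xi+\epsilon(\xi+1)$ on $[0,n]$, with $\epsilon>0$ small. Then the two sides of Theorem \ref{thm:main} are the two sides of \eqref{eq:CM}.
\end{prop}

\begin{proof}
Here every $b_i$ is $1$ and the $\theta_i$ increase. Therefore
\[
W_{f,\alpha}=\prod_{r=1}^k(y_rQ_r)^{\alpha_r-1}y_r,\qquad Q_r=q^{k-r}T_{r-1}\cdots T_1\,\psi\,T_{k-1}^{-1}\cdots T_r^{-1}.
\]
Let $\zeta_r$ be $Q_r$ with $\psi$ replaced by $y_1\psi$. Since $d_+^*d_--d_-d_+^*=(q-1)\psi y_k$, the operator $-q^{-1}z_r$ is $Q_r$ with $\psi$ replaced by $\psi y_k$. Put $Y_r=y_1\cdots y_r$. From $\psi y_i=y_{i+1}\psi$ for $i<k$ we get
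\[
Y_{r-1}\,y_rQ_r=\zeta_rY_{r-1},\qquad \zeta_rY_k=-q^{-1}Y_kz_r .
\]
Hence
\[
W_{f,\alpha}=\zeta_1^{\alpha_1-1}\cdots\zeta_k^{\alpha_k-1}Y_k=(-q)^{k-n}Y_k\,z_1^{\alpha_1-1}\cdots z_k^{\alpha_k-1}.
\]
As $\partial^kY_k=(-1)^kd_-^k$, equation \eqref{eq:nabla} gives $D_{f,\alpha}=\nabla C_\alpha(1)$.

The curve has no crossings. After reflection in a horizontal line, our paths, labellings, $\area$ and $\touch$ are those of \cite{CM}. Call the integer part of a depth its level. Two steps overlap if they start at the same level, in which case the later one is deeper, or if the earlier one starts one level deeper. So $\inv$ is the $\dinv$ of \cite{CM}, and we must show that the sum in \eqref{eq:inv} vanishes. A step $s$ from level $a$ to level $a+1$ is seen by exactly the earlier vertices of level $a+1$. Its contribution is thus the number of earlier moves from level $a+1$ to $a$, minus the number from $a$ to $a+1$. This is zero, because the path begins at level $0$ and $s$ begins at level $a$.
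\end{proof}

\section{Positivity}

\subsection{Convex and concave curves}
Let $Q'_\lambda=\sum_\nu K_{\nu\lambda}(q)s_\nu$ be the transformed Hall--Littlewood polynomials, and let $\omega s_\nu=s_{\nu'}$. The Kostka--Foulkes polynomials $K_{\nu\lambda}(q)$ lie in $\N[q]$, and the raising operator formula for $Q'_\lambda$ reads $\langle\Omega y^\lambda,1\rangle=(-1)^{|\lambda|}\omega Q'_\lambda$; see \cite[Chapter III]{Mac}.

\begin{cor}\label{cor:pos}
If $f$ is convex, then $D_b$ and every $D_{f,\alpha}$ are combinations of the $\omega Q'_\lambda$ with coefficients in $\N[q^{\pm1},1-q,t]$. In particular, the coefficient of each $t^as_\nu$ is nonnegative for $0\le q\le1$. If $f$ is concave, their monomial coefficients lie in $\N[q-1,t]$.
\end{cor}

\begin{proof}
The concave case is immediate from Theorem \ref{thm:main}. In the convex case $\wt(\pi)\in\N[q,1-q]$, so it suffices to treat $\chi(u/v)=(-1)^n\langle\Omega E_u,E_{v^*}\rangle$. By \eqref{eq:perm} we may assume that $v^*$ is decreasing, so that $E_{v^*}=y^\beta$ with $\beta$ weakly decreasing. After a small generic change of $u$, Proposition \ref{prop:slide} writes $y^\beta E_u$ as a combination of polynomials $E_{u'}$ with coefficients in $\N[q,1-q]$. By \eqref{eq:perm} again, $\langle\Omega E_{u'},1\rangle$ is a power of $q$ times $\langle\Omega y^\lambda,1\rangle$ with $\lambda$ weakly decreasing. This is zero if $\lambda_l<0$, and $(-1)^n\omega Q'_\lambda$ otherwise.
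\end{proof}

\subsection{Counterexamples}
Let $F_b(q,t)$ be the coefficient of $s_{1^n}$ in $D_b$, which equals $(-1)^nD_b[-1]$. Setting $X=-1$ in \eqref{eq:Db} gives the constant term evaluated in \cite[Section 2.3]{GHSR}, following \cite{GN}. So $F_b$ is the generalized $q,t$-Catalan number of that paper, from which we need two facts.

First, $F_b=\sum_Sm_1^{b_1}\cdots m_l^{b_l}\,\rho(S)$. The sum is over standard Young tableaux $S$ with $l$ boxes, $m_i=q^{c-1}t^{r-1}$ if $i$ is in row $r$ and column $c$, and
\[
\rho(S)=\prod_{j\ge2}\frac1{(1-1/m_j)(1-qtm_{j-1}/m_j)}\prod_{i<j}\frac{(1-m_i/m_j)(1-qtm_i/m_j)}{(1-qm_i/m_j)(1-tm_i/m_j)},
\]
with all vanishing factors omitted. Second, $F_b(1,1)$ is the number of partitions contained in $(b_2+\dots+b_l,\ b_3+\dots+b_l,\ \dots,\ b_l)$, by \cite[Proposition 1.1]{GHSR}.

\begin{prop}\label{prop:lowest}
Let $b=(10N,9N,\dots,N)$ with $N>810$. The homogeneous component of $F_b$ of lowest degree is
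\[
s_{(9N,8N)}(q,t)\;s_{(7N,6N,5N)}(q^2,qt,t^2)\;s_{(4N,3N,2N,N)}(q^3,q^2t,qt^2,t^3).
\]
\end{prop}

\begin{proof}
Replace $(q,t)$ by $(\epsilon q,\epsilon t)$ and expand each term as a Laurent series in $\epsilon$. With $d_i=\deg m_i$, the monomial $m_1^{b_1}\cdots m_{10}^{b_{10}}$ has degree $N\sum_{i=1}^{10}(d_1+\dots+d_i)$. Call $S$ \emph{minimal} if $d=(0,1,1,2,2,2,3,3,3,3)$. These tableaux fill the diagonals of the shape $(4,3,2,1)$ one after another, each in an arbitrary order. They minimize every partial sum of $d$. If $d_{\min}$ is the degree of their monomials, then the monomial of any other tableau has degree at least $d_{\min}+N$.

The numerator of $\rho(S)$ has at most $90$ factors, each of order at least $-9$ in $\epsilon$, and the factors of the denominator have order at most $0$. So the tableaux which are not minimal contribute only in orders greater than $d_{\min}$.

Now let $S$ be minimal. We have $\rho(S)=\prod_{\mu\ne1}(1-\mu)^{n_\mu}$, where $\mu$ runs over Laurent monomials in $q,t$ and
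\[
\sum_\mu n_\mu\mu=\sum_{j\ge2}\frac1{m_j}\Bigl((1-q)(1-t)\sum_{i<j}m_i-1-qtm_{j-1}\Bigr).
\]
Let $A_a$ be the sum of the monomials of degree $a$ in $q,t$. Then
\[
(1-q)(1-t)(A_0+\dots+A_{a-1})=1-A_a+qtA_{a-1}.
\]
With $a=d_j$, the $j$-th summand above is therefore
\[
\frac1{m_j}\Bigl(-A_a+qtA_{a-1}-qtm_{j-1}+(1-q)(1-t)\sum_{i<j,\ d_i=a}m_i\Bigr).
\]
It has no terms of negative degree, and its part of degree zero is $-\sum_{i\ge j,\ d_i=a}m_i/m_j$. Hence
\[
\rho(S)=\prod_{j<i,\ d_i=d_j}\frac1{1-m_i/m_j}+O(\epsilon).
\]
Summing over the orders of each diagonal gives the stated product, by the Weyl character formula.
\end{proof}

\begin{thm}\label{thm:false}
Let $b=(10N,9N,\dots,N)$ with $N\ge3\cdot10^9$. Then $F_b(q,t)$ has a negative coefficient. Consequently \cite[Conjecture 1.3]{GHSR} and \cite[Conjecture 7.1.1]{BHMPS} are false.
\end{thm}

\begin{proof}
By the Weyl dimension formula, the coefficients of the component in Proposition \ref{prop:lowest} add up to $(N+1)^{1+3+6}$. On the other hand, $F_b(1,1)$ counts the partitions inside $N\cdot(45,36,28,21,15,10,6,3,1)$. Bounding each part separately gives
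\[
F_b(1,1)\le(N+1)^9\prod_{j=2}^{10}\binom j2=2571912000\,(N+1)^9<(N+1)^{10}.
\]
So the remaining coefficients have a negative sum. The sequence $b$ is decreasing, and hence comes from a convex curve, so both conjectures apply to it.
\end{proof}

\begin{rem}
We have not tried to minimize $N$. The exponent $10$ is the dimension of a product of three flag varieties inside the punctual flag Hilbert scheme of ten points, whose expected dimension is $9$. That these schemes can exceed their expected dimension is known; see \cite{GNR}. Our argument leaves Negu\c{t}'s conjecture open for $5\le l\le9$.
\end{rem}

\end{document}
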